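\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Quest}{Question}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inte}{\operatorname{int}}
\title{Hyperbolic branched coverings of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed oriented PL manifold of dimension $n\geq3$ has a branched cover which is a closed hyperbolic manifold. The hyperbolic manifold can be chosen among the finite covers of any given closed arithmetic hyperbolic $n$-manifold of simplest type. In particular, every closed oriented manifold is dominated by a hyperbolic manifold, as conjectured by Kotschick and L\"oh. We also obtain automorphic BLD-mappings from hyperbolic space onto all closed oriented Riemannian manifolds.
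\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Alexander \cite{Al}, every closed oriented PL $n$-manifold is a branched cover of the $n$-sphere. For other targets, the existence of a branched covering $f\colon N\to M$ is a restrictive condition. A basic tool for studying it is the monodromy representation\begin{equation*}
\xymatrix{
& Y \ar[ld] \ar[rd] &\\
N \ar[rr]^f & & M,}
\end{equation*}
in which $M$ is the orbit space of an action of the monodromy group on $Y$, and $N$ is the orbit space of a subgroup. Berstein and Edmonds \cite{BE1} constructed this diagram for compact manifolds. Aaltonen \cite{Aa} determined which completed coverings between PL manifolds, in the sense of Fox, have one. The diagram leads to lower bounds for the degree \cite{BE1} and to non-existence theorems \cite{PS}.

This article concerns existence. Every closed oriented surface has a branched cover of genus at least two, and we ask for the analogue in all dimensions.

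\begin{Quest}\label{Q}
Let $M$ be a closed oriented PL $n$-manifold. Is there a closed hyperbolic $n$-manifold $N$ and a branched covering $N\to M$?
\end{Quest}

For $n=3$ the answer is positive by Brooks \cite{Br}. In that dimension Sun \cite{Su} showed that every closed hyperbolic manifold has a finite cover which \emph{dominates} $M$, that is, maps to $M$ with non-zero degree. Edmonds \cite{Ed} showed that $\pi_1$-surjective maps of degree at least three between closed oriented $3$-manifolds are homotopic to branched coverings.

In higher dimensions the first difficulty is to find any map of non-zero degree. Kotschick and L\"oh \cite{KL} conjectured that every closed oriented manifold is dominated by a hyperbolic manifold. Gaifullin \cite{G2} proved this for $n\leq4$. Ontaneda's hyperbolization \cite{O} gives, in all dimensions, dominating manifolds whose curvature is pinched arbitrarily close to $-1$. To our knowledge the conjecture has been open for $n\geq5$, and Question \ref{Q} for $n\geq4$. Our main theorem answers both.

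\begin{Thm}\label{main}
Let $N$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, $n\geq3$. For every closed oriented PL $n$-manifold $M$ there is a finite cover $N'$ of $N$ and a PL branched covering $N'\to M$.
\end{Thm}

Such manifolds $N$ exist in every dimension. For example, they arise from the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Theorem \ref{main} is a combination of the following two results.

\begin{Thm}\label{dom}
Let $N$ be as in Theorem \ref{main}, let $Z$ be a path-connected space, and let $z\in H_n(Z;\Z)$. Then there is an oriented finite cover $N'$ of $N$ and a continuous map $f\colon N'\to Z$ for which $f_*[N']=kz$ with $k\neq0$.
\end{Thm}

\begin{Thm}\label{virt}
Let $N$ and $M$ be closed oriented PL $n$-manifolds, $n\geq3$. Suppose that $N$ dominates the connected sum of $M$ and $n-1$ copies of $S^1\times S^{n-1}$. Then a finite cover of $N$ is a PL branched cover of $M$.
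\end{Thm}

\noindent\textbf{Domination and automorphic mappings.} Theorem \ref{dom}, applied to a fundamental class, gives the conjecture of Kotschick and L\"oh.

\begin{Cor}
Every closed oriented topological manifold of dimension at least three is dominated by a closed hyperbolic manifold.
\end{Cor}

Theorem \ref{main} also applies when $M$ is itself hyperbolic. Thus any two closed oriented arithmetic hyperbolic $n$-manifolds of simplest type have finite covers which are branched covers of the other manifold, whether or not the two are commensurable.

Recall that an open and discrete map is a BLD-mapping if it changes the lengths of all paths by at most a bounded factor. Orientation-preserving BLD-mappings are quasiregular. Martio and Srebro \cite{MS} constructed automorphic quasiregular mappings $\Hy^n\to S^n$. After passing to a subgroup of finite index, arithmetic lattices of simplest type allow every target.

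\begin{Cor}
Let $M$ be a closed oriented Riemannian $n$-manifold, $n\geq3$. Every cocompact arithmetic lattice of simplest type in $\mathrm{Isom}(\Hy^n)$ has a subgroup $\Gamma$ of finite index for which there is a $\Gamma$-invariant BLD-mapping of $\Hy^n$ onto $M$.
\end{Cor}
\begin{proof}
Pass to a torsion-free subgroup and apply Theorem \ref{main}, using smooth triangulations. A non-degenerate simplicial map distorts length by a bounded factor in the polyhedral metrics, and these are bi-Lipschitz equivalent to the Riemannian metrics. Compose with the covering $\Hy^n\to N'$.
\end{proof}

The proof of Theorem \ref{dom} follows a scheme of Gaifullin \cite{G2}. He showed that it suffices to find a right-angled chamber whose facets are small as seen from a point inside it. Compact right-angled hyperbolic polytopes do not exist for $n\geq5$. Instead we use chambers cut out by orthogonal hypersurfaces, as in the work of Charney and Davis \cite{CD}. These chambers have infinite stabilizers, so the action on the dual cube complex is improper. Lafont and Ruffoni \cite{LR} studied such actions, for a different purpose, by means of the work of Groves and Manning \cite{GM}. We use the Dehn fillings of \cite{GM} to make the cube complex locally finite and measure the size of facets there.

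Theorem \ref{virt} is a virtual analogue of Edmonds' theorem. Its proof uses Alexander's construction, the binding ties of Stallings \cite{St}, and the idea of extending a branched covering after adding trivial sheets, which appears in \cite{BE2} and \cite{HR}.

Our arguments give no useful bound for the degrees, and the branched coverings are not claimed to be normal. We do not know whether Theorem \ref{main} holds for every closed hyperbolic manifold $N$.

The sections are arranged as follows. In Section \ref{pre} we fix terminology and state the results of Groves--Manning and Gaifullin that we use. In Section \ref{degree} we prove Theorem \ref{dom}. In Section \ref{branched} we prove Theorems \ref{virt} and \ref{main}.

\tableofcontents

\section{Preliminaries}\label{pre}

\subsection{Branched coverings and monodromy}
Here and in Section \ref{branched}, manifolds are PL and oriented, and maps are PL. We refer to \cite{RS} for regular neighbourhoods and general position. The manifolds $M$ and $N$ are always connected.

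A map between compact $k$-manifolds is \emph{positive} if the preimage of the boundary is the boundary, and the map is injective and orientation-preserving on every $k$-simplex of some triangulation. A positive map is open and discrete, and its restriction to the boundary is positive. It is a covering over the complement of a polyhedron of codimension two, the set of \emph{branch values}. Points outside this set are \emph{regular values}. A \emph{PL branched covering} is a map between closed manifolds which is positive for suitable orientations.

A branch value is \emph{simple} if, over some neighbourhood of it, the map consists of homeomorphisms and one standard double cover branched along a flat disk of codimension two. Let $\beta$ be an arc of regular values which starts at $y$ and is completed by a simple branch value as its endpoint. Exactly two lifts of $\beta$ meet. They determine a transposition of the fibre over $y$, the \emph{label} of $\beta$. Preceding $\beta$ by a loop conjugates the label by the monodromy of the loop. Hence, if the monodromy group is the full symmetric group and there is a simple branch value, then every transposition is a label.

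Suppose two maps have the same target, and a disk $d$ of codimension one in the target has an unbranched lift under each map. We may cut both domains along these lifts and reglue them crosswise. We call this \emph{cross-joining} along $d$. The new domain is the connected sum of the old ones, and the new map has simple branching over $\partial d$.

For a closed $n$-manifold $M$ we write $M^+=M\#(S^1\times S^{n-1})$.

\begin{Lem}\label{necklace}
Let $m\geq3$. The manifold $M^+$ has an $m$-fold cover $M_m$ which admits a positive map $q\colon M_m\to M$ of degree $m$. All branch values of $q$ are simple, and its monodromy group is the symmetric group $S_m$.
\end{Lem}
\begin{proof}
Choose disjoint flat $(n-1)$-disks $d_1,\dots,d_m$ in $M$. Take $m$ copies of $M$ and cross-join the copies $i$ and $i+1$ along $d_i$, with indices modulo $m$. The result is a cyclic chain of $m$ copies of $M$. This is the $m$-fold cyclic cover of $M^+$ dual to the non-separating sphere. The transpositions $(i\ \,i+1)$ generate $S_m$.
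\end{proof}

\subsection{Cube complexes}
We refer to \cite{BH} for CAT(0) spaces and to \cite{HW} for special groups. Each hyperplane of a CAT(0) cube complex is convex, does not cross itself, and separates the complex into two half-spaces.

Cocompact arithmetic lattices of simplest type are virtually special by Bergeron, Haglund and Wise \cite{BHW}. The same then holds for their quasiconvex subgroups \cite{HW}. We use this only to verify the hypothesis of the following theorem.

\begin{Thm}[Groves--Manning]\label{GM}
Let a hyperbolic group $\Gamma$ act cocompactly on a CAT(0) cube complex $X$. Suppose that the cell stabilizers fix their cells pointwise and are quasiconvex and virtually special. Then $\Gamma$ has a normal subgroup $K$ such that $K\backslash X$ is a CAT(0) cube complex, $\Gamma/K$ is hyperbolic, and $\Gamma/K$ acts on $K\backslash X$ with finite cell stabilizers.
\end{Thm}

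This formulation is the outcome of the induction in the proof of \cite[Theorem D]{GM}. If some cell stabilizer is infinite, Groves and Manning construct a Dehn filling $\Gamma\to\Gamma/K_1$ with the following properties. The quotient $K_1\backslash X$ is a CAT(0) cube complex, the group $\Gamma/K_1$ is hyperbolic, its cell stabilizers are again quasiconvex and virtually special, and the height of the family of stabilizers is strictly smaller. After finitely many steps the height is zero, which means that the stabilizers are finite. The group $K$ is the kernel of the composite quotient map.

\subsection{The Tomei manifold}
Let $\Pi$ be the $n$-dimensional permutahedron. Its facets $\Pi_\omega$ are indexed by the proper non-empty subsets $\omega$ of $\{1,\dots,n+1\}$. Let $e_1,\dots,e_n$ be the standard basis of $(\Z/2)^n$. The \emph{Tomei manifold} is
$$T=\big(\Pi\times(\Z/2)^n\big)/\!\sim,\qquad (y,a)\sim(y,a+e_{|\omega|})\ \text{ for }y\in\Pi_\omega .$$
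It is a closed manifold. We orient it by giving the copy $\Pi\times\{a\}$ the sign $(-1)^{|a|}$, where $|a|$ is the number of non-zero coordinates of $a$.

\begin{Thm}[Gaifullin \cite{G1,G2}]\label{Gai}
Let $Z$ be path-connected and let $z\in H_n(Z;\Z)$. Then there is a connected finite cover $T'$ of $T$ and a continuous map $T'\to Z$ which takes $[T']$ to a positive multiple of $z$.
\end{Thm}

\section{Existence of maps of non-zero degree}\label{degree}

In this section we prove Theorem \ref{dom}. Throughout, $N$ is a closed arithmetic hyperbolic $n$-manifold of simplest type.

\subsection{Orthogonal walls}
By definition, $\pi_1(N)$ is commensurable, up to conjugation, with the integral orthogonal group of a quadratic form over a totally real number field. The form has signature $(n,1)$ at one real place and is definite at the others. Let $\mathcal O$ be the ring of integers of the field. After a change of basis and a scaling, the form is
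$$-a_0x_0^2+a_1x_1^2+\dots+a_nx_n^2,$$
where the $a_i\in\mathcal O$ are positive at the distinguished place. Let $\Lambda$ be the group of matrices over $\mathcal O$ which preserve this form and the upper sheet $\Hy^n$ of the hyperboloid, and which are congruent to the identity modulo $2$. Then $\Lambda$ is a cocompact lattice commensurable with $\pi_1(N)$.

The group $\Lambda$ contains the reflections $x_i\mapsto-x_i$ for $i=1,\dots,n$. A \emph{wall} is the mirror of a $\Lambda$-conjugate of one of these reflections. Since $\Lambda$ is discrete, the family of walls is locally finite.

\begin{Lem}\label{walls}
Distinct walls which meet are orthogonal. Moreover, $\Lambda$ has a torsion-free, orientation-preserving subgroup $\Gamma$ of finite index, no element of which exchanges the sides of a wall or maps a wall to an orthogonal wall.
\end{Lem}
\begin{proof}
Let $\zeta$ be an eigenvalue of an element of finite order in $\Lambda$. Then $\zeta$ is a root of unity and $(\zeta-1)/2$ is an algebraic integer. If $\zeta\neq\pm1$, all conjugates of this integer are non-zero and have modulus less than one, which is impossible. So every element of finite order has order at most two. The product of the reflections in two intersecting walls has finite order, and hence the walls are orthogonal.

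Let $\ell$ be an odd prime which is coprime to $a_1\cdots a_n$. Let $\Gamma$ consist of the elements of $\Lambda$ congruent to the identity modulo $\ell$. Such an element has determinant one and does not have the eigenvalue $-1$. Thus $\Gamma$ preserves orientation and is torsion-free. Each wall has an integral normal vector $v$ with $\langle v,v\rangle=a_i$ for some $i$. For $\gamma\in\Gamma$ we have $\langle\gamma v,v\rangle\equiv a_i$ modulo $\ell$. So $\langle\gamma v,v\rangle$ is neither $0$ nor $-a_i$.
\end{proof}

The walls divide $\Hy^n$ into convex right-angled chambers, which need not be compact. Let $X$ be the dual cube complex. It has one $k$-cube for each face of codimension $k$ of this decomposition, and its hyperplanes correspond to the walls. It is the Davis complex of the right-angled Coxeter group generated by the reflections in the walls, so it is CAT(0); see \cite{D}. The $n$ coordinate walls meet in a point, and therefore $\dim X=n$.

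\begin{Lem}\label{pi}
There is a $\Gamma$-equivariant continuous map $\pi\colon\Hy^n\to X$ such that the preimage of each hyperplane is the corresponding wall, and the preimages of its two half-spaces are the two sides of the wall. The centre of each $n$-cube has exactly one preimage, and $\pi$ is a local homeomorphism there.
\end{Lem}
\begin{proof}
Each point has a ball neighbourhood which meets only the walls through that point. By cocompactness there is $\varepsilon>0$ such that every ball of radius $\varepsilon$ lies in one of these neighbourhoods. Let $y\in\Hy^n$. The walls at distance less than $\varepsilon$ from $y$ span a cube $[-1,1]^k$ of $X$ containing the vertex of a chamber of $y$. Let $\pi(y)$ be the point of this cube whose coordinates are the signed distances from $y$ to these walls, divided by $\varepsilon$. This map has the stated properties.
\end{proof}

\subsection{A chamber with small facets}
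The next proposition replaces the compact right-angled polytopes of low dimensions.

\begin{Prop}\label{chamber}
There is a subgroup $K\subset\Gamma$ and a compact connected $n$-dimensional submanifold $Q\subset K\backslash\Hy^n$ with right-angled corners which has the following properties.
\begin{itemize}
\item[(a)] The boundary of $Q$ is a finite union $F_1\cup\dots\cup F_s$ of non-empty sets, each of which is a union of facets lying in images of walls. At a corner of codimension $k$, the $k$ facets belong to $k$ different sets $F_i$.
\item[(b)] There is a continuous map $\Phi\colon(Q,\partial Q)\to(\Pi,\partial\Pi)$ of degree $\pm1$ which maps each $F_i$ into a facet of $\Pi$.
\end{itemize}
\end{Prop}

\begin{proof}
The group $\Gamma$ is hyperbolic and acts cocompactly on $X$. By Lemma \ref{walls}, the stabilizer of a cube fixes the cube pointwise. This stabilizer acts cocompactly on the dual face, which is a convex subset of $\Hy^n$. Hence it is quasiconvex, and so it is virtually special.

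Let $K$ be the subgroup given by Theorem \ref{GM}, and put $\bar X=K\backslash X$. The hyperbolic group $\Gamma/K$ acts cocompactly on $\bar X$ with finite stabilizers. Thus $\bar X$ is a locally finite CAT(0) cube complex, and its geodesic triangles are $\delta$-slim for some $\delta$. The map $\pi$ descends to a map
$$\bar\pi\colon K\backslash\Hy^n\to\bar X .$$
It is proper, because it is equivariant for two proper and cocompact actions of $\Gamma/K$.

Let $x$ be the centre of an $n$-cube of $\bar X$. By Lemma \ref{pi}, the point $x$ has exactly one preimage under $\bar\pi$, and $\bar\pi$ is a local homeomorphism there. Let $B$ be a closed Euclidean ball of radius $r$ around $x$ inside this cube. Let $\rho\colon\bar X\to B$ be the retraction along geodesics issuing from $x$.

We first show that distant hyperplanes have small images under $\rho$. Let $h$ be a hyperplane at distance $R'\geq R$ from $x$, where $R$ is large, and let $p\in h$ be the point nearest to $x$. Given $y\in h$, consider the point of $[x,p]$ at distance $2\delta+1$ from $p$. Its distance from $[p,y]\subset h$ exceeds $\delta$, so it lies within $\delta$ of $[x,y]$. The geodesics $[x,p]$ and $[x,y]$ are therefore at most $2\delta$ apart at time $R'-2\delta-1$. Convexity of the metric gives
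\begin{equation}\label{small}
\operatorname{diam}\rho(h)\leq\frac{4\delta r}{R-2\delta-1}.
\end{equation}

Since $\Pi$ is a simple polytope, there is a map $\partial\Pi\to\partial\Pi$, homotopic to the identity, which sends a neighbourhood of each facet into that facet. Hence there are $\eta>0$ and a map $\kappa\colon(B,\partial B)\to(\Pi,\partial\Pi)$ of degree one which sends every subset of $\partial B$ of diameter less than $\eta$ into a facet. Fix $R>r$ so large that the right-hand side of \eqref{small} is positive and less than $\eta$. Call a hyperplane \emph{far} if its distance from $x$ is at least $R$.

Let $\bar Q$ be the intersection of the closed half-spaces which contain $x$ and are bounded by far hyperplanes. We claim that $\bar Q$ is compact. Fix a vertex $v$ of the cube of $x$. Every cube meeting $\bar Q$ has a vertex which is separated from $v$ by no far hyperplane. Only finitely many hyperplanes are not far, and a vertex is determined by the hyperplanes separating it from $v$. So there are finitely many such vertices. The claim follows by local finiteness.

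Let $Q$ be the component of $\bar\pi^{-1}(\bar Q)$ containing the preimage of $x$. It is compact, since $\bar\pi$ is proper. The walls through a point of $K\backslash\Hy^n$ are mutually orthogonal. They are mapped to distinct hyperplanes, because hyperplanes of $\bar X$ do not cross themselves. By Lemma \ref{pi}, near any of its points $Q$ is the intersection of one side of each of those walls through the point which map to far hyperplanes. Thus $Q$ has right-angled corners. Property (a) holds for the non-empty sets $Q\cap\bar\pi^{-1}(h)$, where $h$ is far.

Put $\Phi=\kappa\circ\rho\circ\bar\pi|Q$. By \eqref{small}, it maps each $F_i$ into a facet. The map $\rho\circ\bar\pi\colon(Q,\partial Q)\to(B,\partial B)$ has degree $\pm1$, as we see by counting preimages of $x$. Hence $\Phi$ has degree $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dom}]
Let $Q$, $F_1,\dots,F_s$ and $\Phi$ be as in Proposition \ref{chamber}. Let $b_1,\dots,b_s$ be the standard basis of $(\Z/2)^s$, and define
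$$N_1=\big(Q\times(\Z/2)^s\big)/\!\sim,\qquad (y,a)\sim(y,a+b_i)\ \text{ for }y\in F_i .$$
By (a), exactly $2^k$ copies of $Q$ fit together around a corner of codimension $k$. So $N_1$ is a closed connected hyperbolic manifold. We orient it by giving $Q\times\{a\}$ the sign $(-1)^{|a|}$. The transition maps of $N_1$ are products of elements of $K$ and reflections in walls. Hence its holonomy group is contained in $\Lambda$, and it has finite index because $N_1$ is closed. Thus $N_1$ and $N$ have a common finite cover $N_2$.

Choose $\omega_i$ with $\Phi(F_i)\subset\Pi_{\omega_i}$. Let $c\colon(\Z/2)^s\to(\Z/2)^n$ be the homomorphism with $c(b_i)=e_{|\omega_i|}$. The formula $(y,a)\mapsto(\Phi(y),c(a))$ defines a continuous map $N_1\to T$. Since $c$ preserves the parity of $|a|$, every copy of $Q$ is mapped onto a copy of $\Pi$ with the same degree $\pm1$. So this map has non-zero degree, and so does the composite $N_2\to T$.

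Let $T'\to Z$ be given by Theorem \ref{Gai}. Let $N'$ be a component of the pull-back of the covering $T'\to T$ to $N_2$. Then $N'$ is a finite cover of $N$, and $N'\to T'$ has non-zero degree. The composite $N'\to T'\to Z$ is the required map.
\end{proof}

\section{Existence of branched coverings}\label{branched}

In this section we prove Theorems \ref{virt} and \ref{main}. We confine the failure of a map to be positive to a neighbourhood of a polyhedron in the target, and then lower the dimension of this polyhedron. Each of the last $n-1$ steps uses up one summand $S^1\times S^{n-1}$.

\subsection{Stable extension}
Let $\sigma$ be a $k$-ball. A \emph{boundary problem} is a pair $(J,\varphi)$, where $J$ is a compact, possibly disconnected, $k$-manifold and $\varphi\colon\partial J\to\partial\sigma$ is positive. It is \emph{solvable} if $\varphi$ extends to a positive map $J\to\sigma$.

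Suppose $k\geq2$, and let $x\in\partial J$ lie over a regular value $z$ of $\varphi$. Choose a small $(k-2)$-disk around $z$ in $\partial\sigma$. Cross-join $\varphi$ with the identity map of a new copy of $\partial\sigma$ along this disk, using its lift at $x$. The result is a positive map on the boundary of the boundary connected sum $J\natural\sigma$. We say that the new boundary problem arises by a \emph{stabilization} at $x$, and we call the new copy of $\sigma$ the \emph{added sheet}.

A stabilization of a solvable problem is solvable. Indeed, we may assume that the solution is a product on a collar of the boundary. We then cross-join it with the identity map of $\sigma$ along a half-disk in this collar.

\begin{Prop}\label{stable}
Let $k\geq2$, and let $(J,\varphi)$ be a boundary problem in which no component of $J$ is closed. Then a finite sequence of stabilizations, at points lying over distinct points of $\partial\sigma$, makes the problem solvable.
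\end{Prop}

\begin{proof}
We may assume that $J$ is connected. We first extend $\varphi$ after removing some balls from $J$.

View $\sigma$ as a Euclidean simplex. Triangulate $J$ so that $\partial J$ is a full subcomplex and $\varphi$ is linear on its simplices. Send the interior vertices to generic points of $\inte\sigma$ and extend linearly. The resulting map is injective on every $k$-simplex. Let $\ell$ be the number of $k$-simplices on which it reverses orientation.

Let $\sigma^+$ be a larger simplex containing $\sigma$ in its interior. From each of the $\ell$ simplices remove an open ball. Map the rest of the simplex homeomorphically onto the closure of the complement of its former image in $\sigma^+$, keeping the values on the boundary of the simplex. This homeomorphism preserves orientation. Finally attach a collar $\partial J\times[0,1]$ to $J$ and map it onto $\sigma^+\setminus\inte\sigma$ by $\varphi\times\id$. After identifying $\sigma^+$ with $\sigma$, we have a positive map
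$$F\colon J_\ell\to\sigma,$$
where $J_\ell$ is $J$ with $\ell$ open balls removed. It equals $\varphi$ on $\partial J$ and is a homeomorphism on each of the $\ell$ new boundary spheres.

Next we make the branching of $F$ simple in codimension two. Triangulate so that $F$ is simplicial. Let $\tau$ be a $(k-2)$-simplex of $\sigma$ which is not contained in $\partial\sigma$, and let $E$ be its dual $2$-disk. Over the join $\partial\tau*E$, the map $F$ consists of joins of homeomorphisms with branched coverings of disks onto $E$. Replace these by branched coverings with the same boundary values, so that all branch values in $E$ are simple. Doing this for every $\tau$ does not change $F$ on $\partial J_\ell$.

Fix a regular value $z_0\in\partial\sigma$. There are disjoint arcs, starting on $\partial\sigma$ near $z_0$ and ending at simple branch values, whose labels generate the monodromy group of $F$. For $k=2$ take a Hurwitz system, and for $k\geq3$ use general position. The monodromy group is transitive, since $J_\ell$ is connected. So, after numbering the $\ell$ spheres suitably, we find arcs $\beta_1,\dots,\beta_\ell$ in this family such that the label of $\beta_i$ joins the $i$th sphere to $\partial J$ or to an earlier sphere.

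Remove small regular neighbourhoods of $\beta_1,\dots,\beta_\ell$ from $\sigma$, and remove their preimages from $J_\ell$. The remaining target is a ball, and the remaining map is positive. The preimage of the neighbourhood of $\beta_i$ consists of trivial copies and one tunnel, which joins the two boundary components given by the label. On the boundary, the effect is to cross-join the two corresponding sheets along a small disk. Hence the new boundary map arises from $\varphi$ by $\ell$ stabilizations.

It remains to compare the domains. The removed balls and tunnels form disjoint balls in $J$, each meeting $\partial J$ in a disk. So the remaining domain is homeomorphic to $J$ by a homeomorphism which is the identity on $\partial J$ outside finitely many disjoint disks. The same is true of the stabilized manifold $J\natural\sigma\natural\cdots\natural\sigma$, with the same disks. The identification of the two boundaries thus differs from the boundary values of a homeomorphism of the domains by a homeomorphism supported in these disks. The latter is isotopic to the identity, so the identification extends over the domains. Thus the stabilized problem is solvable.
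\end{proof}

\subsection{The defect of a map}
Let $f\colon N\to M$ be a map between closed $n$-manifolds, $n\geq3$.

\begin{Def}
The map $f$ has \emph{defect at most $j$} if there is a regular neighbourhood $H$ of a polyhedron $P\subset M$ of dimension at most $j$ with the following property: in a suitable triangulation, every $n$-simplex on which $f$ is not injective and orientation-preserving is mapped into $H$.
\end{Def}

Thus $f$ has defect at most $-1$ exactly when it is positive.

Suppose $f$ has defect at most $j$, where $0\leq j\leq n-1$, and put $k=n-j$. After enlarging $H$ by a collar, $f^{-1}(H)$ is a manifold with boundary $f^{-1}(\partial H)$. Write $H$ as the union of a regular neighbourhood $H_0$ of the $(j-1)$-skeleton of $P$ and of $j$-handles $\sigma\times D$. Here $\sigma$ is a $k$-ball, $D$ is a $j$-ball, and the handle is attached along $\sigma\times\partial D$. We call $\sigma\times\{0\}$ the \emph{cocore}.

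A PL map is a product over a small ball around a generic point of its target. We apply this to the composite $f^{-1}(\sigma\times D)\to D$. After shrinking $D$, and adding the rest of the handle to $H_0$, we have
$$f^{-1}(\sigma\times D)=J\times D$$
for a compact $k$-manifold $J$. Over $\partial\sigma\times D$ the map $f$ is injective on simplices, so a product structure respecting the simplices of the target lifts to the domain. Hence we may choose the product structures so that $f=\varphi\times\id$ on $\partial J\times D$, where $\varphi$ is positive. After a homotopy supported over $H$, the map $f$ is a product on all of $J\times D$. We then say that $f$ is in \emph{normal form}, and we call $(J,\varphi)$ the boundary problem of the handle.

\begin{Lem}\label{solve}
Suppose that $f$ is in normal form and that the boundary problems of all $j$-handles are solvable. Then $f$ is homotopic to a map of defect at most $j-1$.
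\end{Lem}
\begin{proof}
Let $F$ solve $(J,\varphi)$. Since $\sigma$ is a ball, $f|J\times D$ is homotopic to $F\times\id$ through product maps, relative to $\partial J\times D$. On $J\times\partial D$ this homotopy takes values in $H_0$. Extend it over $f^{-1}(H_0)$, with values in $H_0$ and relative to $f^{-1}(\partial H)$. The resulting map is positive away from the preimage of $H_0$.
\end{proof}

\begin{Lem}\label{closed}
Suppose that $f$ has positive degree and defect at most $j$, where $0\leq j\leq n-1$. Then $f$ is homotopic to a map of defect at most $j$ in normal form for which none of the manifolds $J$ has a closed component.
\end{Lem}

\begin{proof}
Put $f$ in normal form. If $j=0$, a closed component of $J$ would be all of $N$, which is impossible for positive degree. Let $j\geq1$ and suppose that closed components exist. We show how to reduce their number.

There are a closed component $C$ of some $J$, a point $s\in\partial D$, and a component $V$ of $f^{-1}(H_0)$ which contains $C\times\{s\}$ and meets $f^{-1}(\partial H)$. Otherwise, consider the sets $C\times D$ with $C$ closed, together with the components of $f^{-1}(H_0)$ which they meet. These would form an open and closed subset of $N$ mapped into $H$, which is again impossible.

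The map from $V$ to the corresponding component of $H_0$ takes boundary to boundary. It has positive degree, as we see at a generic point of $f(V)\cap\partial H$. Lift it to the cover $\widetilde H$ of this component for which $\pi_1(V)\to\pi_1(\widetilde H)$ is surjective. The lifted map also has positive degree, so it maps $\partial V$ onto $\partial\widetilde H$. Let $\widetilde\sigma$ be the lift of the ball $\sigma\times\{s\}$ which contains the image of $C\times\{s\}$. The points of $\partial\widetilde\sigma$ have preimages in $\partial V$. Hence there is a component $J'$ of $J$, with $\partial J'\neq\varnothing$, such that $J'\times\{s\}$ lies in $V$ and is mapped into $\widetilde\sigma$.

Join the interiors of $C\times\{s\}$ and $J'\times\{s\}$ by an embedded arc in $V$. By surjectivity on $\pi_1$, we may choose the arc so that its image is homotopic in $H_0$, relative to its ends, to a path in $\sigma\times\{s\}$. Prolong both ends radially to $J\times\{0\}$ and call the resulting arc $\alpha$.

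We now perform ambient surgery along $\alpha$, as in \cite{St}. Write $D=[-1,1]\times D'$, with $s=(1,0)$. A neighbourhood of $\alpha$ has coordinates $(a,u,v)$, where $a$ runs along $\alpha$, $u$ lies in a $k$-disk, and $v\in D'$. We choose them so that at both ends the $k$-disk lies in $J$ and $v$ is the given coordinate of $D'$. This is possible, since we are free to choose the orientation of the $k$-disk at one end.

After a homotopy which does not change the preimages of the cocores, $f$ has on this neighbourhood the form $(a,u,v)\mapsto(z,t(a),v)$. Here $z\in\inte\sigma$ is fixed, and $t$ is positive in the interior of $\alpha$ and changes sign at its ends. Subtract from $t$ a bump function supported near $\alpha$, large enough to make it negative along $\alpha$. This replaces two disks in the preimage of the cocore by a tube around $\alpha$. So $C$ and $J'$ are replaced by their connected sum, and the preimages of the other cocores are unchanged. All homotopies were supported over $H$ and fixed on $f^{-1}(\partial H)$. Restoring the normal form near the cocores completes the reduction.
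\end{proof}

\begin{Lem}\label{start}
Every map $f\colon N\to M$ of positive degree is homotopic to a map of defect at most $n-2$.
\end{Lem}
\begin{proof}
By Hopf's theorem \cite{Ep}, we may assume that the preimage of some $n$-ball consists of $\deg f$ balls, each mapped homeomorphically. The closure of the complement of this ball is a regular neighbourhood of a polyhedron of dimension at most $n-1$. So $f$ has defect at most $n-1$.

Apply Lemma \ref{closed} with $j=n-1$. Each $J$ is then a union of intervals. Since $\varphi$ is positive, it maps the initial and terminal point of each interval to the initial and terminal point of $\sigma$. So the boundary problems are solvable, and Lemma \ref{solve} applies.
\end{proof}

\subsection{Lowering the defect}
The sheets needed in Proposition \ref{stable} will be borrowed from a cyclic cover. The number of handles grows with the degree of the cover, but all handles can borrow the same sheets, since they lie over different parts of the target.

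\begin{Prop}\label{step}
Let $0\leq j\leq n-2$. Suppose that $g\colon N\to M^+$ has positive degree and defect at most $j$. Then a finite cover of $N$ admits a map to $M$ of positive degree and defect at most $j-1$.
\end{Prop}

\begin{proof}
By Lemma \ref{closed}, we may assume that $g$ is in normal form without closed components. Let $d=\deg g$. Since $k=n-j\geq2$, Proposition \ref{stable} applies. Choose $m\geq3$ so large that each of the finitely many boundary problems of $g$ becomes solvable after fewer than $m$ stabilizations.

Let $q\colon M_m\to M$ be as in Lemma \ref{necklace}. Let $g_m\colon N_m\to M_m$ be the pull-back of $g$ to the cover $M_m$ of $M^+$. Here $N_m$ is a finite cover of $N$, possibly disconnected. We denote the preimages of $H$, $H_0$ and $P$ in $M_m$ by the same letters. The handles of $H$ have the same boundary problems as before. Let $B$ be the set of branch values of $g_m$ outside $H$. We may compose $g_m$ with isotopies of $M_m$, which move $H$, $P$ and $B$.

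\smallskip
\emph{Step 1: separating the sheets.} By general position we may assume the following. For all $x\in P$ outside a subpolyhedron of dimension less than $j$, the point $q(x)$ is a regular value of $q$ and has no other preimage in $P$. To achieve this, first make $P$ meet the preimages of the disks $d_i$ in dimension less than $j$, and then move the parts of $P$ in the $m$ sheets one at a time.

Triangulate $P'=q(P)$ so that its $(j-1)$-skeleton contains the images of this subpolyhedron and of the $(j-1)$-skeleton of $P$. Fix a point $y_\tau$ in the interior of each $j$-simplex $\tau$ of $P'$. Fix also a branch value $p\notin P'$ of $q$, and finitely many loops outside $P'$ whose monodromy under $q$ generates $S_m$.

By uniqueness of regular neighbourhoods, an isotopy preserving $P$ moves $H$ into any given neighbourhood of $P$, and moves $H_0$ into any given neighbourhood of the $(j-1)$-skeleton of $P$. A small isotopy supported outside $H$ moves $B$ off any given finite subset of the complement of $H$. We apply the latter to $q^{-1}(p)$ and to the preimages of the points $y_\tau$ which are not in $P$. In this way we obtain a regular neighbourhood $H'$ of $P'$ with the following properties.
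\begin{itemize}
\item[(a)] The set $H'$ contains $q(H)$ and misses $p$ and the chosen loops. The map $g_m$ is a covering over a neighbourhood of $q^{-1}(p)$.
\item[(b)] The $j$-handle $h_\tau$ of $H'$ around $y_\tau$ has $m$ disjoint lifts under $q$. One lift is a part $\sigma\times D_\tau$ of a $j$-handle $\sigma\times D$ of $H$, where $D_\tau\subset D$ is a ball. Over each of the other $m-1$ lifts, $g_m$ is a trivial covering of degree $d$.
\end{itemize}
Put $f=q\circ g_m$. Then $f$ is positive over the complement of $H'$.

\smallskip
\emph{Step 2: borrowing sheets.} Fix $\tau$, and identify $h_\tau$ with $\sigma\times D_\tau$. Let $(J,\varphi)$ be the boundary problem of this handle for $g_m$. Choose $r<m$ stabilizations which make it solvable, at points lying over distinct points $z_1,\dots,z_r\in\partial\sigma$. Put $\nu(i)=0$ if the $i$th stabilization is performed on $J$. Put $\nu(i)=l$ if it is performed on the sheet added by the $l$th stabilization. Number the lifts of $h_\tau$ by $0,\dots,m-1$, where $0$ is the lift in $H$.

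The complement of $H'$ is connected, since $j\leq n-2$. By (a), the monodromy group of $q$ over it is $S_m$. Hence for each $i$ there is an arc outside $H'$, starting at the point $z_i$ of the cocore of $h_\tau$ and ending at a branch value of $q$ near $p$, whose label under $q$ is the transposition $(\nu(i)\ \,i)$. By general position, these arcs, for all $\tau$ and $i$, are embedded and disjoint and miss $q(B)$.

Enlarge the cocore $\sigma$ to a ball $\sigma'$ by adding a thin $k$-dimensional tentacle along each of its $r$ arcs, reaching slightly beyond the endpoint. After shrinking $D_\tau$, extend the product structure to an embedding of $\sigma'\times D_\tau$ in $M$. We do this so that the branch set of $q$ meets the tip of each tentacle in the product of a flat $(k-2)$-disk with $D_\tau$. Adding these thickened tentacles to $H'$ gives another regular neighbourhood of $P'$. Its $j$-handles are the sets $\sigma'\times D_\tau$, again with slightly smaller $D_\tau$, and $f$ is in normal form with respect to it.

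\smallskip
\emph{Step 3: the new boundary problems.} Over the $i$th tentacle, $q$ cross-joins the lifts $\nu(i)$ and $i$, and it is trivial on the other lifts. Over the preimage of the tentacle, $g_m$ is a trivial covering of degree $d$. By (b), the boundary problem of $\sigma'\times D_\tau$ for $f$ is therefore obtained as follows. Start with $(J,\varphi)$. For $i=1,\dots,r$, perform one stabilization at each of the $d$ points over $z_i$ which lie over the lift $\nu(i)$; the added sheets are the $d$ sheets over the lift $i$. Finally add disjoint copies of $\sigma'$, mapped homeomorphically, for the unused lifts.

The $r$ chosen stabilizations are among these. We may perform them first, which gives a solvable problem. The remaining stabilizations preserve solvability. So all boundary problems of $f$ are solvable. By Lemma \ref{solve}, whose proof does not use connectedness of the domain, $f$ is homotopic to a map of defect at most $j-1$.

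Each component of $N_m$ is a finite cover of $N$. It maps to $M^+$ with positive degree, and hence it maps to $M_m$ and to $M$ with positive degree. Restricting to a component completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{virt}]
Let $M^{(i)}$ be the connected sum of $M$ and $i$ copies of $S^1\times S^{n-1}$, so that $M^{(i)}=(M^{(i-1)})^+$. Orient $N$ so that it has a map of positive degree to $M^{(n-1)}$. By Lemma \ref{start}, we may assume that this map has defect at most $n-2$.

Proposition \ref{step} turns a map to $M^{(j+1)}$ of positive degree and defect at most $j$ into a map from a finite cover to $M^{(j)}$ of positive degree and defect at most $j-1$. Apply it for $j=n-2,\dots,0$. We obtain a map from a finite cover of $N$ to $M^{(0)}=M$ of defect at most $-1$. This map is positive, so it is a PL branched covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
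By Theorem \ref{dom}, an oriented finite cover of $N$ dominates $M^{(n-1)}$. By Theorem \ref{virt}, a further finite cover is a PL branched cover of $M$.
\end{proof}

\end{document}
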